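\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}

\title{New lower bounds on Hadwiger numbers and\\ spherical codes in normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Hadwiger number} $H(K)$ of a convex body $K\subseteq\bR^d$ counts how many non-overlapping translates of $K$ can touch $K$ at the same time. The question of how small it can be goes back to the 1950s. We show that every convex body satisfies
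$$
H(K)\ge (1-o(1))\sqrt{\frac{3\pi}{32}}\cdot d^{3/2}\log d\cdot\Big(\frac{2}{\sqrt3}\Big)^d ,
$$
which improves the bound $\Omega((2/\sqrt3)^d)$ of Arias-de-Reyna, Ball and Villa from 1998. The right-hand side is, including the constant, the bound of Campos, Jenssen, Michelen and Sahasrabudhe for the Euclidean ball. More generally, we prove that their bound on spherical codes of any fixed acute angle holds in every normed space. The proof combines a stability version of Riesz's rearrangement inequality for convex bodies with a Shearer-type theorem for graphs in which some codegrees are large.
\end{abstract}

\section{Introduction}

For a convex body $K\subseteq\bR^d$, the \emph{Hadwiger number} (or \emph{translative kissing number}) $H(K)$ is the largest size of a family of translates of $K$ that touch $K$ and have pairwise disjoint interiors. By an observation of Minkowski, $H(K)=H(K-K)$, so one may assume that $K=-K$. Then $K$ is the unit ball of a norm $\|\cdot\|$, and $H(K)$ is the largest number of unit vectors with pairwise distances at least $1$.

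Hadwiger~\cite{Had} proved that $H(K)\le 3^d-1$, with equality for the cube. In the plane, Gr\"unbaum~\cite{Gru} showed that $H(K)=6$ unless $K$ is a parallelogram. We refer to Swanepoel~\cite{Swa} for a survey.

Lower bounds that hold for all bodies are harder to obtain. A result of Swinnerton-Dyer~\cite{SD} from 1953 gives $H(K)\ge d^2+d$. Exponential growth was established by Bourgain (see~\cite{FLM}) and by Talata~\cite{Tal}. The best bound that we have found stated in the literature is
\begin{equation}\label{eq:ABV}
H(K)=\Omega\big((2/\sqrt3)^d\big),
\end{equation}
which follows from the work of Arias-de-Reyna, Ball and Villa~\cite{ABV}. One can gain a factor of order $\sqrt d$ in~\eqref{eq:ABV} by comparing $K$ with a Euclidean ball through a rearrangement inequality, as in Gluskin and Milman~\cite{GM}.

For the Euclidean ball $\bB$, a greedy argument gives $H(\bB)=\Omega(\sqrt d\,(2/\sqrt3)^d)$. Jenssen, Joos and Perkins~\cite{JJP} gained a factor of order $d$, and their constant was raised by Gil Fern\'andez, Kim, Liu and Pikhurko~\cite{GKLP}. Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} then gained a further factor of order $\log d$. We show that their bound does not depend on the body being a ball.

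\begin{theorem}\label{thm:had}
Every convex body $K\subseteq\bR^d$ satisfies
$$
H(K)\ge (1-o(1))\sqrt{\frac{3\pi}{32}}\cdot d^{3/2}\log d\cdot\Big(\frac{2}{\sqrt3}\Big)^d,
$$
where the $o(1)$ term tends to $0$ as $d\to\infty$, uniformly in $K$.
\end{theorem}

The known upper bounds on $\min_K H(K)$ are exponentially larger, and we do not narrow the gap between the exponents. On the other hand, any asymptotic improvement of Theorem~\ref{thm:had}, even in the constant, would also improve the Euclidean bound of~\cite{CJMS}.

Theorem~\ref{thm:had} is a special case of a result on codes. For $K=-K$ and $\theta\in(0,\pi/2)$, let $A(K,\theta)$ be the largest number of vectors of norm $1$ whose pairwise distances exceed $2\sin(\theta/2)$. When $K=\bB$, these are the spherical codes in which all angles exceed $\theta$. Let $s_d(\theta)$ be the normalised area of a cap of angular radius $\theta$ on the Euclidean unit sphere of $\bR^d$, so that
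\begin{equation}\label{eq:cap}
s_d(\theta)=(1+o(1))\frac{\sin^{d-1}\theta}{\sqrt{2\pi d}\,\cos\theta}.
\end{equation}

\begin{theorem}\label{thm:code}
Fix $\theta\in(0,\pi/2)$. Uniformly over all convex bodies $K=-K$ in $\bR^d$,
$$
A(K,\theta)\ge(1-o(1))\,\frac{d\log d}{2\,s_d(\theta)}\qquad\text{as }d\to\infty.
$$
\end{theorem}

The case $K=\bB$ is \cite[Theorem~1.2]{CJMS}. Taking $\theta=\pi/3$ and using~\eqref{eq:cap} gives Theorem~\ref{thm:had}, even with pairwise disjoint translates. In particular, every $d$-dimensional normed space contains a finite set whose unique minimum spanning tree has a vertex of at least this degree.

\medskip

The closest earlier result is due to Schildkraut~\cite{Sch}, who extended the bound of~\cite{CJMS} on packings of the whole space to all norms. There the conflict graph is translation invariant, and its codegrees are the volumes of intersections of two translates of $K$. For codes, the neighbourhood of a point $x$ is a set $K\cap(x+tK)$. Its size and shape vary with $x$, and it is an exponentially small part of $x+tK$, so bounds for two translates do not control the relative codegrees. We overcome this with two results.

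Let $t:=2\sin(\theta/2)$, and let $P_K$ be the probability that two independent uniform points of $K$ are at distance at most $t$. Riesz's rearrangement inequality gives $P_K\le P_\bB=\Theta(d^{-1/2}\sin^d\theta)$. If $P_K$ is much smaller than $P_\bB$, then a large code is easy to find. Otherwise, our first result says that a random close pair is nearly Gaussian in relative entropy $D(\cdot\,\|\,\cdot)$.

\begin{theorem}\label{thm:stab}
Let $K=-K$ be a convex body in $\bR^d$, with $d$ large, and let $(X,Y)$ be uniform on $\{(x,y)\in K\times K:\|x-y\|\le t\}$. Choose linear coordinates in which $X$ has covariance $\Id$. Let $X',Y'$ be jointly Gaussian standard vectors with cross-covariance $\cos\theta\cdot\Id$. Then
$$
D\big((X,Y)\,\|\,(X',Y')\big)\le C\log^7 d\cdot\Big(\log d+\log\frac{\sin^d\theta}{P_K}\Big),
$$
where $C$ depends only on a compact subinterval of $(0,\pi/2)$ containing $\theta$.
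\end{theorem}

This controls the codegrees well enough to exclude very large ones, but not well enough to apply the graph theorem of~\cite{CJMS}. Our second result allows exceptional pairs, each at a price that is exponential in its codegree. Here $N[v]$ denotes the closed neighbourhood of $v$.

\begin{theorem}\label{thm:graph}
Let $T$ be sufficiently large. Let $G$ be a finite graph with positive weights $\mu$ on its vertex set $V$, such that $\mu(N[v])\le1$ for all $v$. Write $\mu(u,v):=\mu(N[u]\cap N[v])$ and suppose that
\begin{equation}\label{eq:hyp}
\sum_{(u,v)\in V^2:\ \mu(u,v)>T^{-6}}\mu(u)\mu(v)\,\me^{T\mu(u,v)}\le T^{-12}\mu(V).
\end{equation}
Then $G$ has an independent set of size at least $(T-16)\,\mu(V)$.
\end{theorem}

For example, suppose that $G$ has maximum degree $\Delta$ and codegrees at most $\Delta/\log^7\Delta$. Take $\mu\equiv1/(\Delta+1)$ and $T=\log\Delta-12\log\log\Delta$. Only pairs with $u=v$ contribute to~\eqref{eq:hyp}, and we recover the bound $(1-o(1))|V|\log\Delta/\Delta$ of \cite[Theorem~1.3]{CJMS}. This is also Shearer's bound~\cite{She} for triangle-free graphs.

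We prove Theorem~\ref{thm:graph} in Section~\ref{sec:graph}. The proof uses martingale weights of the kind found in Johansson~\cite{Joh} and in Martinsson and Steiner~\cite{MS}, together with a variance computation from~\cite{CJMS}. Theorem~\ref{thm:stab} is proved in Section~\ref{sec:stab}, by quantifying the heat flow proof of the entropic Brascamp--Lieb inequality~\cite{CLL,CC}. Ball and Nguyen~\cite{BN} and Eldan and Mikulincer~\cite{EM} obtained related stability results for the entropy power inequality, where the two vectors are independent. Section~\ref{sec:code} contains the proof of Theorem~\ref{thm:code}. One of its steps bounds overlaps of neighbourhoods by rearrangement, a technique used for Euclidean codes in~\cite{GKLP}.

\section{Notation}\label{sec:not}

From now on $K=-K$, the dimension $d$ is large, and
$$
t:=2\sin(\theta/2),\qquad \rho:=\cos\theta=1-t^2/2 .
$$
The angle $\theta$ ranges over a fixed compact subinterval of $(0,\pi/2)$. The positive constants $C$ and $c$ depend only on this interval and may change from line to line. All $o(1)$ terms are uniform in $K$ and $\theta$. Logarithms are natural. We keep $\|\cdot\|$ for the norm of $K$, and use $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor.

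We write $h$ for differential entropy and $\gamma_n$ for the standard Gaussian measure on $\bR^n$. We use the chain rule, the data processing inequality, de Bruijn's identity and the Gaussian logarithmic Sobolev inequality, as well as the fact that Gaussians maximise entropy for a given covariance. For probability measures $\mu,\nu$ and an event $E$, data processing gives
\begin{equation}\label{eq:event}
\mu(E)\log(1/\nu(E))\le D(\mu\|\nu)+\log2 .
\end{equation}
A random vector $U$ has \emph{Poincar\'e constant} at most $P$ if $\mathrm{Var}\,f(U)\le P\,\bE|\nabla f(U)|^2$ for all smooth $f$. We quote four results.

\begin{theorem}[Brascamp, Lieb and Luttinger~\cite{BLL}]\label{thm:BLL}
Let $E_1,\dots,E_m\subseteq\bR^d$ have finite volume and let $a_{ji}\in\bR$. The integral $\int\prod_j\one_{E_j}(\sum_ia_{ji}x_i)\dd x_1\cdots\dd x_k$ does not decrease if every $E_j$ is replaced by the centred Euclidean ball of the same volume.
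\end{theorem}

\begin{theorem}[Brascamp and Lieb~\cite{BL}]\label{thm:BL}
If the density of $U$ is the product of $\me^{-|x|^2/2s}$ and a log-concave function, then $U$ has Poincar\'e constant at most $s$.
\end{theorem}

\begin{theorem}[Klartag~\cite{Kla}]\label{thm:KLS}
A log-concave random vector in $\bR^d$ with covariance $\Id$ has Poincar\'e constant $O(\log d)$.
\end{theorem}

The logarithm here has recently been removed (see~\cite{BKL}), but we do not need this.

\begin{theorem}[Royen~\cite{Roy}]\label{thm:Royen}
If $\gamma$ is a centred Gaussian measure and $E,E'$ are closed convex sets symmetric about the origin, then $\gamma(E\cap E')\ge\gamma(E)\gamma(E')$.
\end{theorem}

We also record the value of $P_\bB$.

\begin{lemma}\label{lem:ball}
We have $P_K\le P_\bB=(1+o(1))(1+\rho)^2s_d(\theta)$.
\end{lemma}
\begin{proof}
The inequality follows from Theorem~\ref{thm:BLL}. The uniform measure on $\bB$ is a projection of the uniform measure on the sphere in $\bR^{d+2}$. So if $|x|=r$, then $\bB\cap(\bB+x)$ fills a fraction $2s_{d+2}(\arccos(r/2))$ of $\bB$, and
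$$
P_\bB=\int_0^t d\,r^{d-1}\cdot2s_{d+2}(\arccos(r/2))\dd r .
$$
The function $r\sqrt{1-r^2/4}$ increases on $[0,\sqrt2]$, and its logarithmic derivative at $t$ is $2\rho/((1+\rho)t)$. Laplace's method at the endpoint gives
$$
P_\bB=(1+o(1))\frac{1+\rho}{\rho}\,t^d\,s_{d+2}\Big(\frac{\pi-\theta}2\Big).
$$
By~\eqref{eq:cap}, this equals $(1+o(1))(1+\rho)^2s_d(\theta)$.
\end{proof}

\section{Independent sets in graphs with exceptional pairs}\label{sec:graph}

\subsection{The weight process}

Let $G,\mu,T$ be as in Theorem~\ref{thm:graph}, and put $\zeta:=T^{-5}$ and $\eta:=T^{-6}$. We run a process in continuous time $s\in[0,T]$. Each vertex $v$ carries a weight $w_v$. Initially every vertex is \emph{active} and $w_v=\mu(v)$. Let $p(A)$ be the total weight of the active vertices in a set $A$, and let
$$
p(u,v):=p(N[u]\cap N[v]),\qquad b_v:=\sum_{u\text{ active}}w_u\,\big(p(u,v)-\zeta\big)_+ .
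$$
The rules are as follows.
\begin{itemize}
\item The weight of an active vertex $v$ grows according to $w_v'=w_v\,p(N[v])$.
\item Each active vertex $x$ is \emph{selected} at rate $w_x$. When this happens, all active vertices of $N[x]$ become inactive and their weights are set to $0$.
\item As soon as an active vertex $v$ has $p(N[v])\ge2$ or $b_v\ge\zeta\eta$, it is \emph{frozen}: it becomes inactive and keeps its current weight. This rule also applies at time $0$.
\end{itemize}
There are at most $|V|$ selections and freezings, and they can only decrease the quantities $p(A)$ and $b_v$. Active vertices satisfy $p(N[v])\le2$ and $b_v\le\zeta\eta$, so $w_v\le\me^{2T}\mu(v)$ throughout. The selected vertices form an independent set.

An active weight $w_v$ grows at relative rate $p(N[v])$ and is set to $0$ at the same rate, so $w_v$ is a bounded martingale. While $u$ and $v$ are both active, $w_uw_v$ grows at relative rate $p(N[u])+p(N[v])$ and is set to $0$ at rate $p(N[u]\cup N[v])$. The difference of these rates is $p(u,v)$. Hence, for all $u,v$, including $u=v$,
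$$
M_{uv}(s):=w_u(s)w_v(s)\exp\Big(-\int_0^sp(u,v)\,\one_{\{u,v\text{ active}\}}\Big)
$$
is a bounded martingale.

\begin{lemma}\label{lem:conc}
For each $A\subseteq V$, with probability at least $1-\me^{-T^2/2}$ we have $p(A)\le\me^{1/T}(\mu(A)+\eta)$ at all times in $[0,T]$.
\end{lemma}
\begin{proof}
All sums in this proof are over active vertices. Put $Y:=p(A)+\eta$ and $f_x:=p(A\cap N[x])/Y$. Between jumps $Y'=Y\sum_xw_xf_x$. Selecting $x$ multiplies $Y$ by $1-f_x$, and freezing does not increase $Y$. Moreover,
$$
Y^2\sum_xw_xf_x^2=\sum_{u,v\in A}w_uw_v\,p(u,v)\le\sum_{v\in A}w_v\big(\zeta p(A)+b_v\big)\le\zeta Y^2 .
$$
Let $m:=T^3$. Since $(1-f)^m-1+mf\le m^2f^2/2$ on $[0,1]$, the process $Y^m\me^{-m^2\zeta s/2}$ is a supermartingale. By the maximal inequality, $Y$ exceeds $\me^{1/T}(\mu(A)+\eta)$ before time $T$ with probability at most $\exp(-m/T+m^2\zeta T/2)=\me^{-T^2/2}$.
\end{proof}

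\subsection{Proof of Theorem~\ref{thm:graph}}

Say that a pair $(u,v)$ \emph{fails} if the conclusion of Lemma~\ref{lem:conc} is violated for $A=N[u]\cap N[v]$. Let $F_v$ be the event that $v$ is frozen by time $T$.

\begin{claim}\label{cl:frozen}
$\sum_v\bE[w_v(T)\one_{F_v}]\le16\mu(V)/T$.
\end{claim}
\begin{poc}
Suppose that $v$ is frozen at time $\tau\le T$, and evaluate all quantities just before this happens. Freezing does not change any weight. If $p(N[v])\ge2$, then $(v,v)$ fails. Otherwise $b_v\ge\zeta\eta=T^{-11}$. Thus, on $F_v$,
\begin{equation}\label{eq:frozen}
w_v\le\me^{2T}\mu(v)\one_{\{(v,v)\text{ fails}\}}+T^{11}\sum_uw_uw_v\big(p(u,v)-\zeta\big)_+ .
\end{equation}
There are three cases for a term of the sum.
\begin{itemize}
\item If $(u,v)$ fails, then the term is at most $\me^{6T}\mu(u)\mu(v)\mu(u,v)$.
\item If $(u,v)$ does not fail and $\mu(u,v)\le\eta$, then $p(u,v)\le2\me^{1/T}\eta<\zeta$ and the term is $0$.
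\item If $(u,v)$ does not fail and $\mu(u,v)>\eta$, then $p(u,v)\le\mu(u,v)+2/T\le2$ at all times. So the term is at most $2\me^{T\mu(u,v)+2}M_{uv}(\tau)$.
\end{itemize}
Optional stopping gives $\bE[M_{uv}(\tau)\one_{F_v}]\le\mu(u)\mu(v)$. Also
$$
\sum_u\mu(u)\mu(u,v)=\sum_{x\in N[v]}\mu(x)\mu(N[x])\le1 .
$$
Take expectations in~\eqref{eq:frozen}, sum over $v$, and use Lemma~\ref{lem:conc} and~\eqref{eq:hyp}. The total is at most
$$
(\me^{2T}+T^{11}\me^{6T})\,\me^{-T^2/2}\mu(V)+2\me^2\mu(V)/T\le16\mu(V)/T. \qedhere
$$
\end{poc}

Each $w_v$ is a martingale, and an inactive vertex has weight $0$ unless it is frozen. So Claim~\ref{cl:frozen} gives $\bE\,p(V)\ge(1-16/T)\mu(V)$ at every time in $[0,T]$. The expected number of selected vertices is $\int_0^T\bE\,p(V)\dd s\ge(T-16)\mu(V)$. This proves Theorem~\ref{thm:graph}.

\section{Stability in Riesz's inequality}\label{sec:stab}

In this section $(X,Y)$ and the coordinates are as in Theorem~\ref{thm:stab}. The vectors $X$ and $Y$ have the same law, which is symmetric, log-concave and supported in $K$.

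\subsection{The entropy deficit}

Define
$$
W:=\Big(\frac{X+Y}{2\cos(\theta/2)},\frac{X-Y}{t}\Big),\qquad u_1,u_2:=\Big(\cos\frac\theta2,\pm\sin\frac\theta2\Big),\qquad u_3:=(0,1).
$$
For $u=(a,b)\in\bR^2$ and $w=(w_1,w_2)\in(\bR^d)^2$, write $u\cdot w:=aw_1+bw_2$. Let $X_i:=u_i\cdot W$. Then $X_1=X$, $X_2=Y$ and $X_3=(X-Y)/t$, and all three lie in $K$. With
$$
\beta_1=\beta_2:=\frac1{1+\rho},\qquad\beta_3:=\frac{2\rho}{1+\rho},
$$
we have $\sum_i\beta_i=2$ and $\sum_i\beta_i|u_i\cdot w|^2=|w|^2$. Put
$$
\delta:=\sum_i\beta_ih(X_i)-h(W),\qquad\delta_K:=\log\frac{\sin^d\theta}{P_K}.
$$
The map $W\mapsto(X,Y)$ multiplies volume by $\sin^d\theta$, so $h(W)=2\log\vol(K)-\delta_K$. Therefore
\begin{equation}\label{eq:split}
\delta_K=\delta+\sum_i\beta_i\big(\log\vol(K)-h(X_i)\big),
\end{equation}
and each term of the last sum is non-negative.

For a random vector $U$, write $U^s:=U+\sqrt s\,Z$, where $Z$ is an independent standard Gaussian vector. Let $\phi=\phi_s$ be the \emph{score} of $X^s$, that is, the gradient of the logarithm of its density. Given $X$, expand the map $z\mapsto\phi(X+\sqrt s\,z)$ in Hermite polynomials. Let $\pi_k=\pi_k(s)$ be the expected squared $L^2(\gamma_d)$-norm of its component of degree $k$, and set
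$$
R(s):=\sum_{k\ge2}\pi_k,\qquad Q(s):=\bE\,|\nabla^2\phi(X^s)|^2 .
$$
Both quantities would vanish if $X$ were Gaussian.

\begin{lemma}\label{lem:R}
We have $\delta\ge0$ and $\int_0^\infty R(s)\dd s\le C\delta$.
\end{lemma}
\begin{proof}
Write $W^s=W+\sqrt s\,Z$. Then $X_i^s:=u_i\cdot W^s=X_i+\sqrt s\,Z_i$, where $Z_i:=u_i\cdot Z$ is standard Gaussian. Let $\Phi$ and $\phi_i$ be the scores of $W^s$ and $X_i^s$, evaluated at these vectors. Then $\phi_i=\bE[u_i\cdot\Phi\mid X_i^s]$. By de Bruijn's identity, $\delta(s):=\sum_i\beta_ih(X_i^s)-h(W^s)$ satisfies
$$
-2\delta'(s)=\bE|\Phi|^2-\sum_i\beta_i\bE|\phi_i|^2=\sum_i\beta_i\bE|u_i\cdot\Phi-\phi_i|^2=:e(s).
$$
We have $\delta(s)\to\delta$ as $s\to0$, and $\delta(s)\to0$ as $s\to\infty$ because $\sum_i\beta_i=2$. Hence $2\delta=\int_0^\infty e(s)\dd s\ge0$. It remains to prove that $R(s)\le Ce(s)$.

Since $u_1-u_2-tu_3=0$, we have $\bE|\phi_1-\phi_2-t\phi_3|^2\le Ce(s)$. Condition on $W$. The three summands $\phi_1$, $-\phi_2$, $-t\phi_3$ are then functions of $Z_1,Z_2,Z_3$ respectively. Let $f_{ik}$ be the Hermite component of degree $k$ of the $i$-th summand. The cross-covariance of $Z_i$ and $Z_j$ is $\langle u_i,u_j\rangle\Id$, so Mehler's formula gives
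$$
\bE\big[\,|\phi_1-\phi_2-t\phi_3|^2\mid W\big]=\sum_{k\ge0}\sum_{i,j}\langle u_i,u_j\rangle^k\,\langle f_{ik},f_{jk}\rangle_{L^2(\gamma_d)} .
$$
Each matrix $\Gamma_k:=(\langle u_i,u_j\rangle^k)_{i,j}$ is positive semidefinite with unit diagonal. The $u_i$ are pairwise non-parallel, so the tensors $u_i\otimes u_i$ are linearly independent and $\Gamma_2\succeq c\,\Id$. By the Schur product theorem, $\Gamma_k\succeq c\,\Id$ for all $k\ge2$, with the same $c$. Thus the last display is at least $c\sum_{k\ge2}\|f_{1k}\|_{L^2(\gamma_d)}^2$, whose expectation is $cR(s)$.
\end{proof}

\subsection{From the score to relative entropy}

We first pass from $R$ to $Q$. For this we bound high cumulants by means of Appell polynomials, a device that also appears in recent work on Poincar\'e constants such as~\cite{BK}.

\begin{lemma}\label{lem:Q}
For every $s>0$, we have $s^2Q(s)\le C\log^4d\cdot\big(R(s)+\frac1{ds}\big)$.
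\end{lemma}
\begin{proof}
Fix $y\in\bR^d$ and $j\ge2$, and let $\xi$ have the law of $X$ conditioned on $X^s=y$. Put $\Lambda(\lambda):=\log\bE\,\me^{\langle\lambda,\xi\rangle}$. Differentiating the density of $X^s$ shows that
$$
\nabla^j\phi(y)=s^{-j-1}\kappa,\qquad\text{where }\kappa:=\nabla^{j+1}\Lambda(0).
$$
Define $A_j(x):=\nabla_\lambda^j\,\me^{\langle\lambda,x\rangle-\Lambda(\lambda)}|_{\lambda=0}$. For $j\ge1$ and a symmetric tensor $\Psi$ of order $j$, the polynomial $\langle A_j,\Psi\rangle$ has mean $0$ under the law of $\xi$. Its $i$-th partial derivative is $j\langle A_{j-1},\Psi(e_i,\cdot)\rangle$. By Theorem~\ref{thm:BL}, $\xi$ has Poincar\'e constant at most $s$, so induction on $j$ gives
$$
\bE\langle A_j(\xi),\Psi\rangle^2\le(j!)^2s^j|\Psi|^2 .
$$
Differentiating the identity $\partial_i\Lambda=\bE[\xi_i\me^{\langle\lambda,\xi\rangle-\Lambda}]$ gives $\langle\kappa(e_i,\cdot),\Psi\rangle=\mathrm{Cov}(\xi_i,\langle A_j(\xi),\Psi\rangle)$. As $\mathrm{Var}\,\xi_i\le s$, the Cauchy--Schwarz inequality yields $|\kappa(e_i,\cdot)|^2\le(j!)^2s^{j+1}$. Summing over $i$, we get $s^j|\nabla^j\phi|^2\le(j!)^2d/s$ everywhere. In terms of the Hermite expansion, this gives
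$$
\sum_kk(k-1)\cdots(k-j+1)\,\pi_k=s^j\,\bE|\nabla^j\phi(X^s)|^2\le(j!)^2d/s .
$$

Take $j:=\lceil\log d\rceil$ and $n:=16j^2$. For $k>n$, each of $k-2,\dots,k-j+1$ is at least $n/2$. Therefore
$$
s^2Q(s)=\sum_kk(k-1)\pi_k\le n^2R(s)+(n/2)^{2-j}(j!)^2\frac ds\le n^2\Big(R(s)+8^{-j}\frac ds\Big).
$$
Since $8^j\ge d^2$, the lemma follows.
\end{proof}

Let $D(s):=\frac d2\log(2\pi\me(1+s))-h(X^s)$ be the relative entropy of $X^s$ with respect to the Gaussian with the same covariance.

\begin{lemma}\label{lem:D}
Let $s_0:=d^{-3}$ and $\mathcal Q:=\int_{s_0}^2s^2Q(s)\dd s$. Then $D(s_0)\le C\log^3d\cdot\mathcal Q$.
\end{lemma}
\begin{proof}
Let $B:=-\nabla\phi$ and $U:=(1+s)B-\Id$. All expectations below are taken at the point $X^s$. The vector $X^s$ is log-concave and $B(y)=\Id/s-\mathrm{Cov}(X\mid X^s=y)/s^2$, so $0\preceq B\preceq\Id/s$. Since $X$ is bounded, so are $B$ and its derivatives, which justifies the integrations by parts below.

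Let $\mathcal L:=\partial_s-\frac12\Delta-\phi\cdot\nabla$. The heat equation gives $\frac{\mathrm d}{\mathrm ds}\bE f=\bE\mathcal Lf$ for the functions $f(s,y)$ that we use, and $\mathcal LB=-B^2$. Hence
$$
\mathcal LU=-BU,\qquad\mathcal L|U|^2=-2\tr(BU^2)-(1+s)^2|\nabla B|^2 .
$$
Put $m(s):=s^2\,\bE|U|^2$ and $g(s):=(1+s)\,\bE\tr U$. Using $B\preceq\Id/s$, we obtain for $s\le2$ that
\begin{equation}\label{eq:ode}
m'(s)\ge-9s^2Q(s),\qquad g'(s)=-\bE|U|^2=-m(s)/s^2 .
\end{equation}
Integration by parts gives $\bE|\phi|^2=\bE\tr B$ and $\bE[\phi\otimes X^s]=-\Id$. So $-X^s/(1+s)$ is the orthogonal projection of $\phi$ onto the linear functions of $X^s$, and by de Bruijn's identity
\begin{equation}\label{eq:fisher}
-2D'(s)=\bE\Big|\phi+\frac{X^s}{1+s}\Big|^2=\frac{g(s)}{(1+s)^2}.
\end{equation}

Choose $s_1\in[1,2]$ with $Q(s_1)\le\mathcal Q$, and work at $s=s_1$ for the moment. By Theorem~\ref{thm:KLS}, $X^s$ has Poincar\'e constant at most $P:=C\log d$. Write $\bar B:=\bE B$ and $\bar U:=\bE U$. Two applications of the Poincar\'e inequality give
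$$
\bE|B-\bar B|^2\le P\mathcal Q,\qquad\bE|\phi+\bar BX^s|^2\le P^2\mathcal Q .
$$
By Pythagoras' theorem, the last expectation equals $g(s)/(1+s)^2+|\bar U|^2/(1+s)$. Also $\bE|U|^2=|\bar U|^2+(1+s)^2\bE|B-\bar B|^2$. Thus $g(s_1)$ and $m(s_1)$ are at most $CP^2\mathcal Q$. By~\eqref{eq:fisher} and the logarithmic Sobolev inequality, $D(s_1)\le g(s_1)\le CP^2\mathcal Q$.

Now integrate~\eqref{eq:ode} backwards from $s_1$. On $[s_0,s_1]$ we get first $m(s)\le CP^2\mathcal Q$ and then $g(s)\le CP^2\mathcal Q/s$. Finally,~\eqref{eq:fisher} gives $D(s_0)\le CP^2\mathcal Q\log(2/s_0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stab}}

By~\eqref{eq:split} and Lemma~\ref{lem:R}, we have $0\le\delta\le\delta_K$ and
\begin{equation}\label{eq:hX}
0\le\log\vol(K)-h(X)\le C\delta_K .
\end{equation}
Lemmas~\ref{lem:R}, \ref{lem:Q} and~\ref{lem:D} together give $D(s_0)\le C\log^7d\cdot(\delta_K+1)$.

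Next we remove the noise. As $X\in K$ has variance $1$ in every direction, the symmetric body $K$ contains the Euclidean unit ball. So $\bE\|X^{s_0}\|\le1+\sqrt{s_0d}=1+1/d$. The relative entropy of $X^{s_0}$ with respect to the density $d^d\me^{-d\|x\|}/(d!\,\vol(K))$ is non-negative, which gives $h(X^{s_0})\le\log\vol(K)+C\log d$. With~\eqref{eq:hX}, this yields
$$
D(X\|\gamma_d)=\frac d2\log(2\pi\me)-h(X)\le D(s_0)+C(\delta_K+\log d)\le C\log^7d\cdot(\delta_K+\log d).
$$

Finally, the identity $\sum_i\beta_i|X_i|^2=|W|^2$ and data processing show that
$$
D(W\|\gamma_{2d})=\delta+\sum_i\beta_iD(X_i\|\gamma_d)\le\delta+2\beta_1D(X\|\gamma_d)+\beta_3D(W\|\gamma_{2d}).
$$
The left-hand side is finite and $\beta_3\le1-c$, so $D(W\|\gamma_{2d})\le C\log^7d\cdot(\delta_K+\log d)$. The linear map $W\mapsto(X,Y)$ sends $\gamma_{2d}$ to the law of $(X',Y')$. This proves Theorem~\ref{thm:stab}.

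\section{Spherical codes in normed spaces}\label{sec:code}

Call $K$ \emph{nearly extremal} if $P_K\ge P_\bB/d^2$. In that case $\delta_K\le C\log d$ by Lemma~\ref{lem:ball}. We then use the coordinates of Theorem~\ref{thm:stab}, which together with~\eqref{eq:hX} gives
\begin{equation}\label{eq:near}
D\big((X,Y)\|(X',Y')\big)\le C\log^8d,\qquad\Big|\log\vol(K)-\frac d2\log(2\pi\me)\Big|\le C\log^8d .
\end{equation}
In particular $\vol(K)\ge1$. Since $X\in K$, we also have $\gamma_d(K)\ge\me^{-o(d)}$ by~\eqref{eq:event}.

\subsection{Edge density in a thin shell}

For fixed $\eps\in(0,1/2)$, let $S:=\{x:1-\eps/d<\|x\|\le1\}$. Its volume is $(1-\me^{-\eps}+o(1))\vol(K)$. The next lemma removes the factor $(1+\rho)^2$ from Lemma~\ref{lem:ball}.

\begin{lemma}\label{lem:shell}
If $K$ is nearly extremal, then two independent uniform points of $S$ are at distance at most $t$ with probability at most $(1+C\eps+o(1))\,s_d(\theta)$.
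\end{lemma}
\begin{proof}
For $(a,b)$ in a small fixed neighbourhood of $z:=(1,1)$, put
$$
\Omega_{a,b}:=\{(x,y)\in aK\times bK:\|x-y\|\le t\},\qquad F(a,b):=\frac1d\log\frac{\vol(\Omega_{a,b})}{\vol(K)^2}.
$$
The function $F$ is concave by the Brunn--Minkowski inequality. Let $r:=(a^2+b^2-t^2)/2$ and $F_0(a,b):=\frac12\log(a^2b^2-r^2)$. Note that $F(z)\le\log\sin\theta=F_0(z)$, because $\delta_K\ge0$.

\begin{claim}
$F\ge F_0-o(1)$.
\end{claim}
\begin{poc}
Let $(Z_1,Z_2)$ be a centred Gaussian pair with covariances $a^2\Id$ and $b^2\Id$ and cross-covariance $r\,\Id$. The vectors $Z_1/a$, $Z_2/b$ and $(Z_1-Z_2)/t$ are all standard. By Theorem~\ref{thm:Royen}, the pair lies in $\Omega_{a,b}$ with probability at least $\gamma_d(K)^3\ge\me^{-o(d)}$.

For any fixed $\xi\in(0,1)$, the ball $\{|w|^2\le2d(1-\xi)\}$ has exponentially small $\gamma_{2d}$-measure, and outside it the Gaussian density is at most $(2\pi\me)^{-d}\me^{\xi d}$. So a set of $\gamma_{2d}$-measure $\me^{-o(d)}$ has volume at least $(2\pi\me)^d\me^{-o(d)}$. After a linear change of variables, this gives $\vol(\Omega_{a,b})\ge(2\pi\me)^d\me^{dF_0(a,b)-o(d)}$. Now use~\eqref{eq:near}.
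\end{poc}

Let $v$ be $(1,0)$, $(0,1)$ or $(1,1)$. For small fixed $\xi>0$, concavity gives
$$
\frac{F(z+\xi v)-F(z)}{\xi}\le\frac{F(z)-F(z-\eps v/d)}{\eps/d}\le\frac{F(z)-F(z-\xi v)}{\xi}.
$$
By the claim and $F(z)\le F_0(z)$, we may replace $F$ by $F_0$ in the two outer quotients at a cost of $o(1)$. Letting $\xi\to0$ slowly, the middle quotient is $\partial_vF_0(z)+o(1)$. Both partial derivatives of $F_0$ at $z$ equal $1/(1+\rho)$. By inclusion--exclusion, the probability in the lemma is therefore
$$
(1+o(1))\,P_K\,\Big(\frac{1-\me^{-\eps/(1+\rho)}}{1-\me^{-\eps}}\Big)^2 .
$$
Lemma~\ref{lem:ball} completes the proof.
\end{proof}

\subsection{Overlaps of neighbourhoods}

For $x,y\in K$, put $L_x:=K\cap(x+tK)$ and $\ell(x,y):=\vol(L_x\cap L_y)/\vol(K)$. We bound $\ell$ in two ways. The first bound holds for every $K$ and shows that moderately large overlaps are exponentially rare.

\begin{lemma}\label{lem:C4}
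For independent uniform $x,y\in K$, we have $\bE\,\ell(x,y)^2\le\me^{-cd}P_\bB^3$.
\end{lemma}
\begin{proof}
The left-hand side is the probability that four independent uniform points $x_1,\dots,x_4$ of $K$ satisfy $\|x_i-x_{i+1}\|\le t$ for all $i$ modulo $4$. By Theorem~\ref{thm:BLL}, we may assume that $K=\bB$.

Take a uniformly random quadruple satisfying these conditions, and let $\Gamma:=(\bE\langle x_i,x_j\rangle)_{i,j}$. By rotation invariance, the quadruple has covariance $\Gamma\otimes\Id/d$. Its entropy is at most that of the Gaussian with this covariance, and $\vol(\bB)=d^{-O(1)}(2\pi\me/d)^{d/2}$. So the probability in question is at most $d^{O(1)}(\det\Gamma)^{d/2}$.

By symmetry, $\Gamma$ is circulant with first row $(a,b,r,b)$, where $a\le1$ and $2(a-b)\le t^2$. Adding $1-a$ to all entries does not decrease the determinant, so we may assume that $a=1$ and $b\ge\rho$. The eigenvalues are then $1+r\pm2b$ and, twice, $1-r$. Hence $2\rho-1\le r\le1$, and
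$$
\det\Gamma\le f(r):=(1-r)^2\big((1+r)^2-4\rho^2\big).
$$
Expanding both sides, one checks that
$$
(1-\rho^2)f(r)=\big((1-\rho^2)^2-(r-\rho^2)^2\big)^2-\rho^2(1-r)^4 .
$$
In our range $|r-\rho^2|\le1-\rho^2$, and $r$ cannot equal both $\rho^2$ and $1$. So $f(r)<(1-\rho^2)^3$, and by compactness $\det\Gamma\le(1-c)\sin^6\theta$. The lemma follows, as $P_\bB=\Theta(d^{-1/2}\sin^d\theta)$.
\end{proof}

The second bound shows that, after a few points are discarded, large overlaps are superexponentially rare.

\begin{lemma}\label{lem:close}
If $K$ is nearly extremal, then there is $K'\subseteq K$ with $\vol(K')\ge(1-o(1))\vol(K)$ such that, for every $x\in K'$,
$$
\vol\{y\in K':\ell(x,y)\ge P_\bB/\log^3d\}\le d^{-(1/2-o(1))d}\,\vol(K).
$$
\end{lemma}
\begin{proof}
Given $X=x$, the law $\mu_x$ of $Y$ is uniform on $L_x$. Given $X'=x$, the law $\nu_x$ of $Y'$ is Gaussian with mean $\rho x$ and covariance $(1-\rho^2)\Id$. Let $k(x):=D(\mu_x\|\nu_x)$. By~\eqref{eq:near} and the chain rule, $\bE\,k(X)\le C\log^8d$. Put
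$$
\omega(x):=(k(x)+1)\,\vol(L_x)/\vol(K).
$$
The density of $X$ is proportional to $\vol(L_x)$, so the average of $\omega$ over $K$ is $P_K(\bE\,k(X)+1)\le CP_\bB\log^8d$. By Markov's inequality, $K':=\{x\in K:\omega(x)\le P_\bB\log^9d\}$ has volume $(1-o(1))\vol(K)$.

Let $x,y\in K'$ be distinct, and let $E$ be the half-space of points that are closer to $\rho y$ than to $\rho x$ in the Euclidean metric. Both $\nu_x(E)$ and $\nu_y(E^c)$ are at most $\me^{-\rho^2|x-y|^2/8}$. By~\eqref{eq:event},
$$
\ell(x,y)\le\frac{\vol(L_x\cap E)+\vol(L_y\cap E^c)}{\vol(K)}\le\frac{8(\omega(x)+\omega(y))}{\rho^2|x-y|^2}\le\frac{CP_\bB\log^9d}{|x-y|^2}.
$$
So $\ell(x,y)\ge P_\bB/\log^3d$ forces $|x-y|\le C\log^6d$. A Euclidean ball of this radius has volume at most $(C\log^6d/\sqrt d)^d$, and $\vol(K)\ge1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:code}}

Let $\theta_0$ be the given angle. Fix a small $\eps>0$, let $d$ be large in terms of $\eps$, and define $\theta$ by
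$$
t=2\sin(\theta/2)=2\sin(\theta_0/2)+2\eps/d .
$$
By~\eqref{eq:cap}, $s_d(\theta)\le(1+C\eps)s_d(\theta_0)$. Radial projection onto the boundary of $K$ moves each point of $S$ by less than $\eps/d$. So it suffices to find $(1-C\eps)\,d\log d/(2s_d(\theta))$ points of $S$ whose pairwise distances exceed $t$.

Suppose first that $K$ is not nearly extremal. Two uniform points of $S$ are then within distance $t$ with probability at most $q_0:=4P_\bB/(\eps d)^2$. Sample $\lfloor1/q_0\rfloor$ points and delete one point from each close pair. On average at least half of the points remain, which is more than we need.

Now let $K$ be nearly extremal, and put $S':=S\cap K'$, with $K'$ from Lemma~\ref{lem:close}. Then $\vol(S')=(1-o(1))\vol(S)\ge\eps\,\vol(K)/2$. By Lemma~\ref{lem:shell}, two uniform points of $S'$ are within distance $t$ with probability less than $q:=(1+C\eps)s_d(\theta)$. Note that $q=\Theta(P_\bB)$.

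Sample $n$ independent uniform points of $S'$, and join two of them if they are within distance $t$. Keep $d$ fixed and let $n$ be sufficiently large. Then some outcome has the following properties, where pairs are ordered and may have $u=v$.
\begin{enumerate}
\item[(a)] At most $qn^2$ pairs have $u\in N[v]$.
\item[(b)] Every pair satisfies $|N[u]\cap N[v]|\le\big(2\ell(u,v)/\eps+P_\bB/d^7\big)n$.
\item[(c)] At most $\me^{-cd}P_\bB\,n^2$ pairs have $\ell(u,v)\ge P_\bB/d^7$.
\item[(d)] At most $d^{-(1-\eps)d/2}n^2$ pairs have $\ell(u,v)\ge P_\bB/\log^3d$.
\end{enumerate}
Indeed, (b) follows from Hoeffding's inequality and a union bound. The other three follow from the law of large numbers, using Lemma~\ref{lem:C4} with Markov's inequality for (c), and Lemma~\ref{lem:close} for (d).

Property (a) controls only the average degree. We turn it into a bound on all weighted degrees by a penalised form of the optimisation of Motzkin and Straus~\cite{MoS}.

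\begin{claim}\label{cl:weights}
Some induced subgraph $G$, with vertex set $V$, has positive weights $\mu$ such that $\mu(V)=1/((1+\eps)q)$, and $\mu(N[v])\le1$ and $\mu(v)\le1/(\eps qn)$ for all $v\in V$.
\end{claim}
\begin{poc}
Over all probability vectors $\sigma$ on the $n$ points, minimise
$$
f(\sigma):=\sum_v\sigma(v)\sigma(N[v])+\eps qn\sum_v\sigma(v)^2 .
$$
By (a), the uniform vector has $f\le(1+\eps)q$. At a minimiser, the partial derivatives of $f$ are equal on the support $V$ of $\sigma$. As $f$ is a quadratic form, this means that
$$
\sigma(N[v])+\eps qn\,\sigma(v)=f(\sigma)\le(1+\eps)q\qquad\text{for all }v\in V.
$$
Take $\mu:=\sigma/((1+\eps)q)$.
\end{poc}

We apply Theorem~\ref{thm:graph} to $G$ and $\mu$ with $T:=(\frac12-\eps)\,d\log d$. By (b) and Claim~\ref{cl:weights},
$$
\mu(u,v)\le\frac{2\ell(u,v)/\eps+P_\bB/d^7}{\eps q}.
$$
Hence $\mu(u,v)\le T^{-6}$ unless the pair is counted in (c), and $\mu(u,v)\le1/\log^2d$ unless it is counted in (d). In every case $\mu(u,v)\le1$. The left-hand side of~\eqref{eq:hyp} is therefore at most
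$$
\frac1{(\eps q)^2}\Big(\me^{-cd}P_\bB\,\me^{T/\log^2d}+d^{-(1-\eps)d/2}\,\me^T\Big)\le\frac1{(\eps q)^2}\Big(\me^{-cd+o(d)}P_\bB+d^{-\eps d/2}\Big).
$$
Since $q=\Theta(P_\bB)$ and $q\ge\me^{-Cd}$, this is less than $T^{-12}\mu(V)$. So $G$ has an independent set of size at least
$$
\frac{T-16}{(1+\eps)q}\ge(1-C\eps)\,\frac{d\log d}{2\,s_d(\theta)} .
$$
Its points lie in $S$ and their pairwise distances exceed $t$. As $\eps$ was arbitrary, Theorem~\ref{thm:code} follows, and with it Theorem~\ref{thm:had}.

\end{document}
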